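\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{con}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Bs}{Bs}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\ddiv}{div}
\DeclareMathOperator{\wt}{wt}

\begin{document}
\title[An effective form of Mumford's criterion]{Rationally connected varieties --\\ an effective form of Mumford's criterion}
\author{Claude}
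\date{Autonomous unpublished manuscript}

\begin{abstract}
A complex projective manifold of dimension $n$ without holomorphic covariant tensors of positive degree at most $2^{2^{28n^3}}$ is rationally connected. Doubly exponential growth of the bound cannot be avoided.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Rational connectedness of a complex projective manifold forces all its holomorphic covariant tensors to vanish. Mumford proposed that this property is a characterisation.

\begin{con}\label{mum}
A projective manifold $X$ with $H^0\big(X,(\Omega^1_X)^{\otimes m}\big)=0$ for every $m\geq1$ is rationally connected.
\end{con}

Threefolds were treated in \cite{KMM92}. In general, the task is to find a nonzero tensor on every manifold whose canonical class is pseudoeffective. Lazi\'c and Peternell \cite{LP17} did so for fourfolds with $\nu(X,K_X)\neq2$. The nonvanishing theorem in the recent preprint \cite{Ope26} now gives Conjecture \ref{mum} in every dimension.

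For surfaces, Castelnuovo's criterion says more: only the degrees $m\leq4$ have to be tested. Our main result is an explicit criterion of this kind in all dimensions.

\begin{thm}\label{main}
Let $X$ be a projective manifold of dimension $n$. If
$$H^0\big(X,(\Omega^1_X)^{\otimes m}\big)=0\quad\text{for }1\leq m\leq 2^{2^{28n^3}},$$
then $X$ is rationally connected.
\end{thm}

The bound has the correct shape, as we show in Section \ref{sec:lower}:

\begin{thm}\label{lower}
For all large $n$ there is a projective $n$-fold $X$, smooth and of general type, with $H^0\big(X,(\Omega^1_X)^{\otimes m}\big)=0$ for $1\leq m\leq 2^{2^{(n-4)/2}}$.
\end{thm}

Theorem \ref{main} comes from an explicit form of nonvanishing. A boundary is called \emph{standard} if its coefficients are $1$ or of the form $1-1/k$.

\begin{thm}\label{iitaka}
Let $(X,\Delta)$ be a projective klt pair of dimension $n$ with $\Delta$ standard and $K_X+\Delta$ pseudoeffective. Then for some positive integer $m\leq2^{2^{27n^3}}$ the system $|\lfloor m(K_X+\Delta)\rfloor|$ is nonempty and defines the Iitaka fibration.
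\end{thm}

Theorems \ref{main} and \ref{iitaka} depend on \cite{Ope26} only through the existence of good minimal models. The case of general type does not depend on it at all. Throughout the paper we put
$$e_1=128,\qquad e_n=10n^4e_{n-1}.$$
The following is a special case of Theorem \ref{thm:big}.

\begin{thm}\label{gt}
If $X$ is a projective manifold of general type of dimension $n$, then $\vol(K_X)\geq2^{-e_n}$, and $|mK_X|$ is birational for all $m\geq2^{e_n}$.
\end{thm}

The existence of some constants in Theorem \ref{gt} is the theorem of Hacon--McKernan, Takayama and Tsuji, see \cite{HM06,Tak06}. Birkar and Zhang \cite{BZ16} bounded the Iitaka fibration in terms of the dimension and of invariants of its general fibre. To my knowledge, bounds for indices and for Iitaka fibrations which depend only on the dimension have been announced by OpenAI in the series containing \cite{Ope26}. They would give Theorem \ref{main} with an unspecified constant, and we do not use them. I know of no earlier explicit bound in any dimension $n\geq4$, even for varieties of general type.

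The main new step is the volume bound. If the canonical volume is $\delta^n$ with $\delta$ small, then the cone over the canonical model has about the same volume but dimension $n+1$. Its natural scale $\delta^{n/(n+1)}$ is therefore much larger than $\delta$. This produces integral divisors which are too small to be compatible with adjunction.

Several ideas are borrowed. Section \ref{sec:minima} builds on \cite{EKL95,HK03,AI20}. Lemmas \ref{lem:lct} and \ref{lem:upper} and Theorem \ref{thm:big}(b) are quantitative versions of arguments in \cite{HMX14,BZ16}. Two further ideas go back to OpenAI's work on nonvanishing and indices, as I recall it: gaining jets from an additional $\C^*$-direction, and comparing jets on a product with jets along the diagonal by a determinant. There the comparison uses Frobenius; here we use a Wronskian.

\section{Preliminaries}

Varieties are complex, normal and projective unless stated otherwise. By \cite{Ope26}, nonvanishing holds for projective manifolds, and nef log canonical divisors of lc pairs with rational boundary are semiample. By \cite{Has18}, the first statement implies the existence of log minimal models. Thus:

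\begin{thm}\label{thm:ab}
An lc pair $(X,\Delta)$ with rational boundary and $K_X+\Delta$ pseudoeffective has a good minimal model.
\end{thm}

We use generalised pairs \cite{BZ16}, call them simply pairs, and write them as $(T,N)$ with $N=B+M$. Here $B$ has rational coefficients in $[0,1]$, and $M$ is the b-divisor given by a nef $\Q$-divisor on some birational model. Its traces are also denoted by $M$. We always write $D=K_T+N$, and $A(E)$ is the log discrepancy of a divisor $E$ over $T$. For $N'=B'+tM$, the notation $N'\leq N$ means $B'\leq B$ and $t\leq1$. In this case $(T,N')$ is lc if $(T,N)$ is.

We use three facts from \cite[\S4 and Theorem 1.5]{BZ16}. Every lc pair has a $\Q$-factorial dlt modification. If $T$ is $\Q$-factorial and klt, $(T,N)$ is lc and $D$ is not pseudoeffective, then some $D$-MMP ends with a Mori fibre space. Finally, lc thresholds satisfy the ACC when the dimension, the set of coefficients and the Cartier index of the nef part are fixed.

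Below, $K_T$ and $M$ are actual divisors rather than classes.

\begin{dfn}
Let $R\geq2$ be an integer. A pair $(T,N)$, together with a positive integer $r\leq R$, is \emph{$R$-bounded} if:
\begin{enumerate}
\item[(i)] for every prime divisor $E$ over $T$, the coefficient of $E$ in $rM$ has denominator $r_E\leq R$;
\item[(ii)] for every prime divisor $P$ on $T$, its coefficient $b_P$ in $B$ satisfies $b_P\geq1-1/q_P$.
\end{enumerate}
Here $q_E$ is the denominator of the coefficient of $E$ in the pullback of $rD$.
\end{dfn}

A pair with standard boundary and $M=0$ is $2$-bounded with $r=1$. Changing $K_T$ or $rM$ by a principal divisor does not affect the definition.

\begin{rem}\label{rem:R}
(1) The definition gives
\begin{equation}\label{eq:round}
q_EA(E)\in\tfrac1{rr_E}\Z\qquad\text{and}\qquad\lceil jrD-B\rceil\leq\lfloor jrD\rfloor\quad\text{for }j\in\Z.
\end{equation}

(2) Conditions (i) and (ii) survive birational contractions, raising a coefficient to $1$, and extracting divisors with coefficient $1$. A coefficient $1$ may also be replaced by $1-1/k$ with $k$ sufficiently divisible.

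(3) Take a model on which $M$ descends and has snc support. Every nonnegative integral combination of the coefficients of $rM$ along components with a common point has denominator at most $R$, as one sees from monomial valuations. Hence (i) is preserved by any pullback whose image is not contained in $\Supp M$. In particular, general fibres of $R$-bounded pairs are $R$-bounded.
\end{rem}

The next lemma shows that (ii) passes to lc centres.

\begin{lem}\label{lem:int}
Let $(Y,N)$ be $R$-bounded and let $\Theta\geq0$ be $\Q$-Cartier. Let $p\colon W\to Y$ be a sufficiently high log resolution and write
$$K_W+S+\Psi+M=p^*(D+\Theta),$$
where $S$ is prime and not a component of $\Psi$. Assume that $p(S)\not\subseteq\Supp D$, and that the coefficients of $\Psi$ are less than $1$ over a neighbourhood of the generic point of $p(S)$. Let $h\colon S\to V$ be the map to the normalisation of $p(S)$. For a prime divisor $P\subseteq V$, let $t_P$ be the lc threshold of $h^*P$ with respect to $(S,\Psi|_S)$ over the generic point of $P$. Then $t_P\leq1/q$, where $q$ is the denominator of $\alpha=\ord_P(rD|_V)$.
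\end{lem}

\begin{proof}
Assume $t_P>0$ and localise $Y$ at the image of the generic point of $P$. By the Koll\'ar--Shokurov connectedness theorem, $h$ has connected fibres, all coefficients of $\Psi$ are now less than $1$, and $P$ is the only closed point of $V$. Put $\Lambda=\lceil p^*(jrD)-\Psi\rceil$. Kawamata--Viehweg vanishing gives $R^1p_*\OO_W(\Lambda-S)=0$.

Let $u\in\C(V)^*$ satisfy $\ord_Pu+j\alpha>-t_P$. Then $h^*u$ is a section of $\Lambda|_S$, so it lifts to a section $\tilde u$ of $\Lambda$. By \eqref{eq:round} we have $\ddiv\tilde u+jrD\geq0$ on $Y$. Restricting to $V$ gives $\ord_Pu+j\alpha\geq0$. Thus $\Z+\Z\alpha=\frac1q\Z$ does not meet the interval $(-t_P,0)$.
\end{proof}

\begin{cor}\label{cor:adj}
Let $(T,N)$ be lc and $R$-bounded, and let $S_0$ be a component of $\lfloor B\rfloor$. Then adjunction gives an lc $R^2$-bounded pair on the normalisation of $S_0$.
\end{cor}

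\begin{proof}
Replace $r$ by $rr_{S_0}$ and move $M$ and $D$ off $S_0$. Then apply Remark \ref{rem:R}(3) and Lemma \ref{lem:int} with $\Theta=0$.
\end{proof}

Suppose in addition that $T$ is $\Q$-factorial and that $S$ is reduced with $S_0\leq S\leq\lfloor B\rfloor$. Let $N_t$ be obtained by adjunction to $S_0$ from $S+t(N-S)$. It is affine and increasing in $t$, and $N_0\geq0$. Hence
\begin{equation}\label{eq:Nt}
tN_1\leq N_t\leq N_1\qquad\text{for }0\leq t\leq1.
\end{equation}

\section{Successive minima}\label{sec:minima}

Let $L$ be an ample $\Q$-divisor on a variety $Y$ of dimension $\ell$, and let $x\in Y$ be very general. Let $\Bs(t,x)$ be the intersection of the supports of all effective $G\sim_\Q L$ with $\mult_xG>t$. The \emph{successive minima} $\eps_1\geq\dots\geq\eps_\ell$ of $L$ are
$$\eps_i=\inf\{t\mid\operatorname{codim}_x\Bs(t,x)<i\}.$$
Thus $\eps_1$ is the supremum of the numbers $\mult_xG$, and $\eps_1\geq(L^\ell)^{1/\ell}$. Ambro and Ito \cite{AI20} prove that $\eps_\ell$ is the Seshadri constant of $L$ at $x$, and that
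\begin{equation}\label{eq:AI}
\textstyle\prod\eps_i\leq L^\ell\leq\ell!\prod\eps_i.
\end{equation}
We also need the differentiation lemma \cite{EKL95}, \cite[\S3]{AI20}: if $V$ is a component of $\Bs(t,x)$ through $x$, then $\mult_VG\geq\mult_xG-t$ for every $G$ as above.

\begin{lem}\label{lem:gap}
Assume that $\eps_{c+1}\leq\eps_c/8$, and put $d=\ell-c$. Then $Y$ has a rational fibration whose fibre through $x$ has closure $V$ of dimension $d$, such that:
\begin{enumerate}
\item[(a)] $L^d\cdot V\leq2^\ell\ell!\min\{\eps_{c+1}^d,(L^\ell)^{d/\ell}\}$;
\item[(b)] some effective $G\sim_\Q L$ has $\mult_VG\geq\eps_c/2$;
\item[(c)] there is an effective $\Theta\sim_\Q\lambda L$ with $\lambda\leq2\ell/\eps_c$ such that, near the generic point of $V$, the pair $(Y,\Theta)$ is lc and $V$ is its only lc centre.
\end{enumerate}
\end{lem}

\begin{proof}
Put $a=\eps_{c+1}$ and let $V$ be a component of $\Bs(2a,x)$ through $x$ of codimension $c$. It is a component of $\Bs(t,x)$ for $2a\leq t<\eps_c$. A very general $y\in V$ is very general in $Y$, and differentiation gives $\Bs(2a,y)\subseteq\Bs(5a,x)$. The latter set coincides with $V$ near $y$. So $\Bs(2a,y)$ has exactly one component $V_y$ of codimension $c$ through $y$, and $V_y=V$. The construction can be made over the generic point of $Y$. Hence $y\mapsto V_y$ is a rational map to the Chow variety, and this is the fibration.

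Choose successively effective divisors $G_1,\dots,G_c\sim_\Q L$ which meet properly at $x$ and satisfy $\mult_xG_i>3\eps_i/4$. Then $\mult_VG_i\geq\eps_i/2$, which gives (b). Intersecting them one at a time, and keeping only the components through $x$, we find
$$L^\ell\geq(L^d\cdot V)\prod_{i\leq c}(\eps_i/2).$$
Now (a) follows from \eqref{eq:AI}.

Finally, for suitable $k$ a subsystem of $|kL|$ has base locus $\Bs(3\eps_c/4,x)$ and multiplicity at least $k\eps_c/2$ along $V$. To obtain (c), take the average of many general members and multiply it by its lc threshold at the generic point of $V$.
\end{proof}

\begin{lem}\label{lem:sub}
Let $(Y,N)$ be lc and $R$-bounded, with $\lambda_0L-D$ nef for some $\lambda_0\geq0$. Let $V$ be the closure of a very general fibre of a rational fibration, with $d=\dim V$, and let $\Theta\sim_\Q\lambda L$ have the property in Lemma \ref{lem:gap}(c). Then a resolution $V'$ of $V$ carries an lc $R$-bounded pair, with nef part $M|_{V'}$, whose adjoint divisor $D'$ satisfies
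$$D'\geq D|_{V'}\qquad\text{and}\qquad\vol(D')\leq(\lambda_0+2R^2\lambda)^d\,L^d\cdot V.$$
\end{lem}

\begin{proof}
Let $p\colon Y'\to Y$ be a log resolution on which $M$ descends and the fibration is a morphism, and let $V'$ be the fibre. Give a prime divisor $E\subseteq Y'$ the coefficient $1-A(E)$ if $A(E)\leq1/q_E$, and the coefficient $1$ otherwise. This pair is lc and $R$-bounded. So is its restriction to $V'$, and
$$D'=D|_{V'}+\sum_{A(E)>1/q_E}A(E)\,E|_{V'}.$$

By tie-breaking, which changes $\lambda$ arbitrarily little, we may assume that $(Y,\Theta)$ has a unique lc place over the generic point of $V$. Apply the canonical bundle formula to this place of $(Y',p^*\Theta)$, as in \cite{Kaw98} or \cite[\S8.6]{Kol07}. Since $K_{Y'}|_{V'}=K_{V'}$, we get
$$\lambda L|_{V'}\sim_\Q\Gamma+J,$$
where $\Gamma=\sum\gamma_PP$ is the discriminant and $J$ is the pushforward of a nef divisor. We have $\Gamma\geq0$ by Lemma \ref{lem:int} for $(Y',0)$. Moreover $\Gamma\cdot L^{d-1}\leq\lambda L^d\cdot V$.

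Let $P$ be a component of $E|_{V'}$ which is not contracted by $p$. The threshold $t_P$ for $(Y,N+\Theta)$ equals $A(E)-\gamma_P$. So $\gamma_P\geq A(E)-1/q_E$ by Lemma \ref{lem:int}. If this difference is positive, it is at least $1/(R^2q_E)$ by \eqref{eq:round}, and then $A(E)\leq2R^2\gamma_P$. Therefore
$$D'\cdot L^{d-1}\leq(\lambda_0+2R^2\lambda)\,L^d\cdot V.$$
The Khovanskii--Teissier inequality finishes the proof.
\end{proof}

\begin{lem}\label{lem:sec}
Let $(Y,N)$ be $R$-bounded with $D$ nef. If $k\eps_\ell>2\ell$, then $|\lceil kL+rD-B\rceil|$ is birational.
\end{lem}

\begin{proof}
Let $p\colon W\to Y$ be a sufficiently high log resolution. By Kawamata--Viehweg vanishing on the blow-up of two very general points, the divisor $K_W+\lceil p^*(kL+(r-1)D)+M\rceil$ separates these points. Its pushforward is $\lceil kL+rD-B\rceil$.
\end{proof}

\section{Maximal Kodaira dimension}

\begin{thm}\label{thm:big}
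Let $(T,N)$ be an lc $R$-bounded pair of dimension $n\geq1$.
\begin{enumerate}
\item[(a)] If $D$ is big, then $\vol(D)\geq R^{-e_n}$, and $|\lfloor mD\rfloor|$ is birational for every multiple $m\geq R^{e_n}$ of $r$.
\item[(b)] If $(1-R^{-e_n})N\leq N'\leq N$ and $K_T+N'\equiv0$, then $D\equiv0$.
\end{enumerate}
\end{thm}

\begin{proof}[Proof for $n=1$]
Assume $0<\deg D<1/2$. By (ii), at most four points have $q_P>1$. Order them so that $q_1\leq q_2\leq\cdots$, and put $Q_j=q_1\cdots q_j$ and $Q_0=1$. Raise the coefficients of all these points after the $j$-th to $1$. The new degree is positive with denominator at most $R^5Q_j$. Hence
$$\deg D+4/q_{j+1}\geq1/(R^5Q_j),$$
where the second summand is absent if no point is left. Take the first $j$ with $\deg D\geq1/(2R^5Q_j)$. For $i<j$ we have $Q_{i+1}\leq R^8Q_i^2$, so $Q_j\leq R^{120}$ and $\deg D\geq R^{-126}$. Now (a) follows from Lemma \ref{lem:sec} and \eqref{eq:round}. In (b) we have $0\leq\deg D\leq3R^{-128}$, so $\deg D=0$.
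\end{proof}

For the rest of the section let $n\geq2$, assume the theorem in lower dimensions, and put
$$Q=R^{2e_{n-1}},\qquad\text{so that}\qquad R^{e_n}=Q^{5n^4}.$$
The volume bound and (b) then hold with the constant $1/Q$ for $R^2$-bounded pairs of smaller dimension. For $\ell\leq n+1$, the number $Q$ exceeds $(2\ell)^\ell$, $4^\ell\ell!$ and $9\ell R^2$. In the next three lemmas, $(T,N)$ is $R$-bounded of dimension $n$.

\begin{lem}\label{lem:lct}
If $T$ is $\Q$-factorial and $(T,(1-1/Q)N)$ is lc, then $(T,N)$ is lc.
\end{lem}

\begin{proof}
Suppose more generally that, for some reduced $S\leq\lfloor B\rfloor$, the largest $t$ for which $(T,S+t(N-S))$ is lc lies in $[1-1/Q,1)$. Let $p\colon T'\to T$ be a dlt modification of this pair. Define $S'$ and $N'$ by adding the reduced exceptional divisor to the transforms of $S$ and $N$. If $(T',N')$ is not lc, we are in the same situation with a strictly larger $t$. By the ACC we may therefore assume that $(T',N')$ is lc.

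Now $K_{T'}+N'=p^*D-E$ with $E\geq0$ exceptional, and $E\neq0$ since $(T,N)$ is not lc. Some component $S_0$ of $E$ is covered by contracted curves on which $E$ is negative \cite[Lemma 3.6.2]{BCHM}. On a general fibre of $S_0\to p(S_0)$, the divisor $K_{T'}+S'+t(N'-S')$ is numerically trivial and $K_{T'}+N'$ is not. By Corollary \ref{cor:adj} and \eqref{eq:Nt}, this contradicts (b) in lower dimension.
\end{proof}

\begin{lem}\label{lem:upper}
Let $T$ be $\Q$-factorial and let $\tau\in[1-1/(2Q),1]$ be rational. If $(T,\tau N)$ is klt and $K_T+\tau N\equiv0$, then $\vol(N)\leq Q^{n+1}$.
\end{lem}

\begin{proof}
Otherwise $\vol(N/2Q)>n^n$, so some effective $\Theta\sim_\Q N/2Q$ has multiplicity greater than $n$ at a general point. For some $s\in(0,1)$, the pair given by $(\tau-s/2Q)N+s\Theta$ is lc but not klt. Let $(T',\Psi)$ be a dlt modification, with reduced part $S=\sum S_i\neq0$. Let $N'$ be the transform of $N$, with the coefficients along $S$ set equal to $1$. Put $D_t=K_{T'}+S+t(N'-S)$. Then
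$$K_{T'}+\Psi\equiv0,\qquad\Psi\geq S+(1-1/Q)(N'-S),\qquad D_\tau\equiv\sum a_iS_i,$$
where the $a_i>0$ are log discrepancies of $(T,\tau N)$.

Run an MMP for $K_{T'}+\Psi-\epsilon\sum a_iS_i$ with $\epsilon$ small, and keep the notation on the resulting Mori fibre space. There $(T',N')$ is lc by Lemma \ref{lem:lct}. Over the base, $D_\tau$ is ample and $-D_{1-1/Q}$ is nef. So $D_1$ is relatively ample, and $D_t$ is relatively trivial for some $t\in[1-1/Q,1)$. If the base is not a point, restrict to a general fibre. Otherwise restrict to a component of $S$. Either way we contradict (b) in lower dimension.
\end{proof}

\begin{lem}\label{lem:signed}
Let $(T,B)$ be log smooth and let $M$ descend to $T$. Assume that $D$ is big and $\Q$-linearly equivalent to a divisor, not necessarily effective, supported on $\lfloor B\rfloor$. Then $\vol(D)\geq Q^{-n-3}$.
\end{lem}

\begin{proof}
By \cite{BFJ09} we have $\vol(D)=\langle D^{n-1}\rangle\cdot D$, and $\langle D^{n-1}\rangle\cdot S=0$ for every prime divisor $S$ in the augmented base locus $\mathbf B_+(D)$. So some component $S$ of $\lfloor B\rfloor$ is not in $\mathbf B_+(D)$. Lower the other coefficients $1$ slightly, as in Remark \ref{rem:R}(2). This does not increase the volume, and still $D\sim_\Q H+G$ with $H$ ample, $G\geq0$ and $S\not\subseteq\Supp G$.

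For small $\epsilon$, the divisor $(1+\epsilon)D\sim_\Q K_T+B+\epsilon G+(M+\epsilon H)$ is equivalent to the adjoint divisor of an ordinary klt pair. By \cite{BCHM} we may replace $T$ by a minimal model of $D$. The divisor $S$ survives and $D|_S$ is big. Corollary \ref{cor:adj} and induction give $D^{n-1}\cdot S\geq1/Q$.

Let $g>0$ be the largest number in $[0,1/(2Q)]$ such that $D-gN$ is pseudoeffective. Then
$$\vol(D)\geq gD^{n-1}\cdot N\geq g/Q,$$
so we may assume $g<1/(2Q)$. For rational $g'\in(g,1/(2Q))$, run an MMP for $D-g'N$ to a Mori fibre space $T'$. By Lemma \ref{lem:lct}, the pair $(T',N)$ is lc. As $D$ is big, $K_{T'}+\tau N$ is trivial on the fibres for some $\tau\in(1-g',1)$. By (b) in lower dimension, the base is a point. Lemma \ref{lem:upper} now gives $\vol(D)\leq(1-\tau)^nQ^{n+1}$. Letting $g'\to g$ we find $g/Q\leq g^nQ^{n+1}$. Hence $g\geq Q^{-n-2}$, and the lemma follows.
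\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:big}(a)]
By Remark \ref{rem:R}(2) and \cite{BCHM}, we may assume that $(T,N)$ is klt and $D$ is ample. Put $\delta=\vol(rD)^{1/n}$.

\smallskip
\emph{Step 1.} Let $Y$ carry an lc $R$-bounded pair of dimension $\ell\leq n+1$ with adjoint divisor $D_Y$. Let $L$ be ample with $L-D_Y$ nef. Say that $L$ has a \emph{gap} at $c$ if $\eps_{c+1}<Q^{-3}\min\{1,\eps_c\}$. For the associated subvariety $V$, Lemmas \ref{lem:gap} and \ref{lem:sub} give
$$\vol(D')\leq2^\ell\ell!\Big(\frac{5\ell R^2\eps_{c+1}}{\min\{1,\eps_c\}}\Big)^d<\frac1Q.$$
By induction, it is thus impossible that $d<n$ and $D_Y|_V$ is big. In particular, $rD$ has no gap on $T$, and
\begin{equation}\label{eq:sesh}
\eps_n(rD)\geq Q^{-3n}\min\{1,\delta\}.
\end{equation}
We claim that
\begin{equation}\label{eq:delta}
\delta^{1/(n+1)}\geq Q^{-3n^2}.
\end{equation}
This implies $\vol(D)=(\delta/r)^n\geq Q^{-5n^4}$. Together with \eqref{eq:sesh}, Lemma \ref{lem:sec} and \eqref{eq:round}, it also gives the birationality. To prove the claim, assume $\delta\leq1$ and put $\rho=\delta^{n/(n+1)}$.

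\smallskip
\emph{Step 2.} Consider the compactified Seifert bundle
$$\pi\colon Y=\operatorname{Proj}_T\bigoplus_{k\geq0}\Big(\bigoplus_{j=0}^k\OO_T(\lfloor jrD\rfloor)\,t^j\Big)\longrightarrow T.$$
It has disjoint sections $T_0$ and $T_\infty$, and $\ddiv t=T_0-T_\infty+\pi^*(rD)$. Over a prime divisor $P\subseteq T$ lies a single prime divisor $P_Y$, and $\pi^*P=q_PP_Y$. In particular $\pi^*(rD)$ is integral. The boundary
$$T_0+T_\infty+\sum\big(1-q_P(1-b_P)\big)P_Y$$
is effective by (ii). With the pullback of $M$ it defines an $R$-bounded pair with $D_Y=\pi^*D$. This pair is lc, as one checks on the birational model $T'\times\PP^1$, where $T'$ is a log resolution of $T$.

The divisor $T_\infty$ is nef, $L=T_\infty+\pi^*(rD)$ is ample, and $L-D_Y$ is nef. We have $L^{n+1}=(2^{n+1}-1)\delta^n$, hence $\rho\leq(L^{n+1})^{1/(n+1)}\leq2\rho$.

Suppose $L$ has a gap for which $V$ is a union of fibres of $\pi$. By \eqref{eq:sesh} and Lemma \ref{lem:gap}(a),
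$$(Q^{-3n}\delta)^{d-1}\leq(rD)^{d-1}\cdot\pi(V)\leq L^d\cdot V\leq Q\rho^d.$$
Since $d\leq n$, we have $\rho^d/\delta^{d-1}\leq\delta^{1/(n+1)}$, and \eqref{eq:delta} follows. By Step 1, two cases remain: either $L$ has no gap, or it has a gap at $c=1$ and $V$ is generically finite over $T$.

\smallskip
\emph{Step 3.} In both cases we construct effective $\Q$-divisors $\Gamma_0,\Gamma_\infty$ on $T$ such that:
\begin{itemize}
\item their coefficients along each $P$ lie in $q_P^{-1}\Z$;
\item $\Gamma_\infty-\Gamma_0$ is $\Q$-linearly equivalent to a positive multiple of $D$;
\item $mD-\Gamma_0-\Gamma_\infty$ is $\Q$-effective for some $m$ with $1+m\leq Q^{3n+1}/\rho$.
\end{itemize}

If there is no gap, then $\eps_{n+1}(L)\geq Q^{-3n}\rho$. By Lemma \ref{lem:sec}, the integral divisor $kL+\pi^*(rD)$ has a section for some $k\leq3(n+1)Q^{3n}/\rho$. A nonzero coefficient of this polynomial in $t$ is a section $f$ of $\lfloor jrD\rfloor$ with $1\leq j\leq2k+1$. Take $\Gamma_0=0$ and $\Gamma_\infty=\ddiv f+jrD$.

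In the other case, $V$ is defined over $\C(T)$ by an irreducible polynomial $\sum_{j=0}^kf_jt^j$ with $k\geq1$ and $f_0f_k\neq0$. Let $\Gamma$ be the coefficientwise minimum of the divisors $\ddiv f_j+jrD$ with $f_j\neq0$, and put
$$\Gamma_0=\ddiv f_0-\Gamma,\qquad\Gamma_\infty=\ddiv f_k+krD-\Gamma.$$
The first two properties are clear. The divisor of the polynomial is $V+\pi^*\Gamma-kT_\infty$, so $V\sim kT_0+\pi^*\Gamma_\infty$. By Lemma \ref{lem:gap}(b), there is a rational $u\geq\rho/2$ for which
$$L-uV\sim_\Q(1-uk)T_0+\pi^*(2rD-u\Gamma_\infty)$$
is $\Q$-effective. Sections of multiples of the right hand side are polynomials in $t^{-1}$. Looking at a coefficient and using that $D$ is ample, we see that $2rD-u\Gamma_\infty$ is $\Q$-effective. So we can take $m=4r/u$.

\smallskip
\emph{Step 4.} On a sufficiently high log resolution of $T$, give the coefficient $1$ to all exceptional divisors and to all components of $\Gamma_0+\Gamma_\infty$, and keep the other coefficients of $B$. The resulting adjoint divisor $D^+$ satisfies the hypotheses of Lemma \ref{lem:signed}. Since $1-b_P\leq1/q_P$, its pushforward to $T$ is at most $D+\Gamma_0+\Gamma_\infty$. Therefore
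$$Q^{-n-3}\leq\vol(D^+)\leq(1+m)^n\vol(D)\leq\big(Q^{3n+1}\delta/\rho\big)^n.$$
Thus $\delta^{1/(n+1)}=\delta/\rho\geq Q^{-3n-4}$, which proves \eqref{eq:delta}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:big}(b)]
Put $\eta=R^{-e_n}$. After a dlt modification, $(T,N')$ is $\Q$-factorial and dlt. Suppose that the pseudoeffective class $D\equiv N-N'$ is not zero. For small $\epsilon$, an MMP for $K_T+N'-\epsilon(N-N')$ ends with a Mori fibre space $T'$ on which $D$ is relatively ample. The pair $(T',N')$ is lc, hence so is $(T',N)$ by Lemma \ref{lem:lct}. By induction the base is a point. So $K_{T'}+\tau N\equiv0$ for some $\tau\in[1-\eta,1)$. Part (a) and Lemma \ref{lem:upper} give, on $T'$,
$$\eta\leq\vol(D)=(1-\tau)^n\vol(N)\leq\eta^nQ^{n+1},$$
which is false.
\end{proof}

\section{Kodaira dimension zero}

The \emph{index} of a pair with $K_X+\Delta\sim_\Q0$ is the least $h\geq1$ for which $h(K_X+\Delta)$ is principal. Put
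$$I_0=2,\qquad I_n=I_{n-1}^{\,e_{2n+1}}.$$

\begin{thm}\label{thm:index}
An lc pair $(X,\Delta)$ of dimension at most $n$, with $\Delta$ standard and $K_X+\Delta\sim_\Q0$, has index at most $I_n$.
\end{thm}

Let $Z\to X$ be the index one cover. It carries a rational top form $\omega$ whose divisor is $-D_Z$, where $D_Z$ is the reduced preimage of $\lfloor\Delta\rfloor$. A generator of the Galois group multiplies $\omega$ by a primitive $h$-th root of unity. If $(X,\Delta)$ is klt, then $Z$ is canonical and $K_Z\sim0$.

The proof is by induction on $n$. We first derive the consequences of the theorem which the induction needs.

\begin{lem}\label{lem:char}
Assume Theorem \ref{thm:index} for $n$. Let $(Z,D_Z)$ be lc of dimension at most $n$, and let $\omega$ be a rational top form with divisor $-D_Z$. If $g$ is a birational automorphism of finite order and $g^*\omega=\zeta\omega$, then $\zeta$ has order at most $I_n$.
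\end{lem}

\begin{proof}
Take a log resolution on which $g$ acts regularly, with the polar divisor of $\omega$ as boundary. Its quotient by $g$ is an lc pair with standard boundary and Kodaira dimension zero. If $h$ is the index of a good minimal model of this pair, then $\omega^h$ is $g$-invariant.
\end{proof}

By \cite{HP19}, a canonical variety $Z$ with $K_Z\sim0$ has a quasi-\'etale cover which is a product of an abelian variety, Calabi--Yau varieties and irreducible symplectic varieties. Call it a \emph{product cover}. A non-abelian factor $F$ has strongly stable tangent sheaf \cite{GGK19}. The spaces $H^i(F,\OO_F)$ have dimension at most one, and they vanish for odd $i<\dim F$.

\begin{lem}\label{lem:prod}
Let $\Pi$ be the \'etale fundamental group of $Z_{\rm reg}$. Let $\Pi^+$ be its extension by a finite group of automorphisms of $Z$, or by the absolute Galois group of a field of definition. Then some product cover has a group which is normal in $\Pi^+$, and $\Pi^+$ permutes its factors.
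\end{lem}

\begin{proof}
Let $\prod\Pi_i\subseteq\Pi$ belong to a product cover, and let $\Pi'$ be the intersection of its conjugates in $\Pi^+$. The tangent sheaf of the cover given by $\Pi'$ splits into summands coming from the factors. There are no homomorphisms between different summands, and the non-abelian ones are simple; this can be checked on a product cover above it. Hence $\Pi^+$ permutes the summands. So it permutes the groups $\Pi'\cap\Pi_i$ of their general leaves. Take the product of these groups.
\end{proof}

Next let $F$ be the generic fibre of a family over a curve, and let $t$ be a parameter at a point $0$. Let $(F,\Delta_F)$ be klt, and let $\omega$ be a rational $r$-canonical form on $F$ with divisor $-r\Delta_F$. Define
$$\wt(\omega)=\min_G\frac{\ord_G\big(\omega\otimes(dt/t)^r\big)+r}{\ord_Gt},$$
where $G$ runs over the prime divisors over $0$ on models of the family. A computation in snc coordinates, see \cite{BJ17}, shows that $\int_{F_t}|\omega|^{2/r}$ is comparable to $|t|^{2\wt(\omega)/r}$ times a power of $|\log|t||$. Thus the weight is unchanged by finite covers of $F$ and additive on products. Under base change it is multiplied by the ramification index.

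\begin{lem}\label{lem:wt}
Assume Theorem \ref{thm:index} for $n=\dim F$. If $\Delta_F$ is standard and $r$ is the index of the geometric generic fibre, then $\wt(\omega)$ has denominator at most $I_n^{2n}$.
\end{lem}

\begin{proof}
Work over the fraction field of the henselisation at $0$, and pass to the index one cover. The absolute Galois group is $\widehat\Z$, so the extension $\Pi^+$ splits and the cover from Lemma \ref{lem:prod} descends. After a base change of degree at most $n!$, its factors descend too. Since $n!(2nI_n)^n\leq I_n^{2n}$, it suffices to show that the weight of a volume form $\omega$ on a single factor $F$ has denominator $e\leq2nI_n$.

If $F$ is abelian, a primitive $e$-th root of unity is an eigenvalue of the monodromy on the middle integral cohomology, see \cite[\S3]{FM00}. So $\varphi(e)\leq4^n$ and $e\leq2\cdot16^n\leq I_n$.

Otherwise take a relative good dlt minimal model $(\mathcal X,X_{0,\rm red})$ of an snc model of $F$. It exists by \cite{HX13}, applied after subtracting a small multiple of the fibre. Near $X_0$ we have
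$$\ddiv(\omega\wedge dt/t)+X_{0,\rm red}=\wt(\omega)X_0.$$
So $e$ divides all multiplicities of $X_0$, and the normalised base change $\mathcal Z$ by $t=s^e$ is quasi-\'etale over $\mathcal X$. The pair $(\mathcal Z,Z_{0,\rm red})$ is dlt, and $\Omega=s^{-e\wt(\omega)}\omega\wedge ds/s$ has divisor $-Z_{0,\rm red}$. A generator $\sigma$ of the covering group multiplies $\Omega$ by a primitive $e$-th root of unity $\zeta$.

The higher direct images of $\OO_{\mathcal Z}$ are locally free by \cite{Kol86} and duality. So the spaces $H^i(Z_0,\OO_{Z_0})$ have the same dimensions as for $F$, and $\sigma$ acts on the top one by $\zeta^{-1}$. If $\dim F$ is odd, the alternating trace of $\sigma$ is $1-\zeta^{-1}$, which is nonzero unless $e=1$. If $\dim F$ is even, the alternating trace is a sum of at most $n$ characters. In both cases we may assume that $\sigma^i$ has nonzero alternating trace for some $1\leq i\leq n$.

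By \cite{BFQ79}, $\sigma^i$ has a fixed point on $Z_0$. It preserves the smallest stratum through this point, and it multiplies the residue of $\Omega$ there by $\pm\zeta^i$. Lemma \ref{lem:char} gives $e\leq2nI_n$.
\end{proof}

\begin{pro}\label{pro:cbf}
Assume Theorem \ref{thm:index} for $n-1$. Let $(X,\Delta)$ be klt of dimension $n$ with $\Delta$ standard. Let $f\colon X\to T$ be a contraction with $\dim T>0$ and $K_X+\Delta\sim_{\Q,T}0$. Then $T$ carries a klt $R$-bounded pair with $R=I_{n-1}^{2n}$, such that $r(K_X+\Delta)-f^*(rD)$ is principal.
\end{pro}

\begin{proof}
Let $r\leq I_{n-1}$ be the index of the general fibre. Choose a rational $r$-canonical form $\Omega$ and a $\Q$-divisor $D$ with $\ddiv\Omega+r\Delta=f^*(rD)$. Let $B$ be the discriminant and put $M=D-K_T-B$, on every model of $T$. By \cite{Amb04} this is a klt pair.

Write $\Omega=\omega\otimes\theta^r$, where $\theta$ is the top form defining $K_T$. By the definition of the discriminant, the coefficient of a divisor $E$ in $rM$ is the weight of $\omega$ over a general curve transversal to $E$. So (i) follows from Lemma \ref{lem:wt}.

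Let $G\subseteq X$ be a prime divisor dominating $P\subseteq T$, with multiplicity $a$ in $f^*P$ and coefficient $1-1/b$ in $\Delta$. Then $q_P$ divides $ab$, and $1-b_P\leq1/(ab)$. This gives (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:index}]
Assume the theorem for $n-1$, and let $\dim X=n$. Let $h$ be the index and $Z$ the index one cover, with Galois group $G=\langle g\rangle$ and $g^*\omega=\zeta\omega$.

\smallskip
\emph{Step 1. The pair is not klt.} We may assume that $(X,\Delta)$ is $\Q$-factorial and dlt. The cover is \'etale at the generic points of the lc centres, so $(Z,D_Z)$ is dlt. The variety $Z$ is klt and uniruled. Its MRC fibration $Z\dashrightarrow U$ is $G$-equivariant and almost holomorphic, with rationally connected general fibre $F$ \cite{HM07}. We have $K_F+D_F\sim0$ and $D_F\neq0$.

Suppose some stratum $Z_1$ of $D_Z$ is generically finite over $U$. Then $g(Z_1)$ is another minimal stratum dominating $U$. By the theory of $\PP^1$-links \cite[Theorems 4.40 and 4.45]{Kol13}, there is a birational map $g(Z_1)\dashrightarrow Z_1$ over $U$ which identifies the residues of $\omega$ up to sign. Its composite with $g$ has finite order, since $Z_1\dashrightarrow U$ is generically finite. Lemma \ref{lem:char} gives $h\leq2I_{n-1}$.

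Otherwise the dual complex $\mathcal D$ of $D_F$ has dimension at most $\dim F-2$. We argue as in \cite{KX16}. We have $H^i(F,\OO_F)=0$ for $i>0$, and by duality $H^i(F,\OO_F(-D_F))=0$ for $i<\dim F$. Since $H^i(\mathcal D,\C)$ embeds in $H^i(D_F,\OO_{D_F})$, the complex $\mathcal D$ is $\Q$-acyclic. So is its quotient by the monodromy, which is the complex of the strata dominating $U$. By the Lefschetz fixed point theorem, $g$ preserves one of these strata. It acts on the residue by $\pm\zeta$, and again $h\leq2I_{n-1}$.

\smallskip
\emph{Step 2. Products.} From now on $(X,\Delta)$ is klt. Lift $g$ to the cover from Lemma \ref{lem:prod}. If this cover is abelian, then $\varphi(h)\leq4^n$, so $h\leq I_n$. If it has several factors, the $n!$-th power of the lift acts on each of them. Then $h\leq n!\,I_{n-1}^n\leq I_n$ by Lemma \ref{lem:char}.

Crepant birational pairs have the same index. So we may assume that $n\geq2$, that $H^1(Z,\OO_Z)=0$, and that the index one cover of every crepant model with standard boundary has stable cotangent sheaf. By \cite{BCHM}, we can extract from $X$ exactly the divisors lying below crepant divisors over $Z$. Their coefficients are standard. Thus we may also assume that $X$ is $\Q$-factorial and $Z$ is terminal.

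\smallskip
\emph{Step 3. Some effective divisor $H$ on $X$ has $0<\kappa(H)<n$.} Choose $H$ with $d=\kappa(H)$ minimal. A good minimal model of $(X,\Delta+\epsilon H)$ gives a contraction $f\colon X'\to T$ with $\dim T=d$. After a further MMP over $T$, no divisor of $X'$ is mapped to a subset of codimension at least two \cite[Theorem 1.8]{Bir12}. Proposition \ref{pro:cbf} gives an $R$-bounded pair on $T$ with $D\sim_\Q0$. Put $B_0=\sum(1-1/q_P)P\leq B$.

On a small $\Q$-factorialisation of $T$, the divisor $K_T+B_0$ is not pseudoeffective. Otherwise a multiple of it would have a section. On the index one cover of $X'$, all multiplicities over $P$ are divisible by $q_P$. So this section would pull back to a regular tensor. It would give a subsheaf of rank $d$ and nonnegative degree in the cotangent sheaf, contradicting stability.

Run a $(K_T+B_0)$-MMP to a Mori fibre space $T'$. Its base is a point, since otherwise a hyperplane section of the base would give a divisor on $X$ of Iitaka dimension strictly between $0$ and $d$. So $N'=B-B_0+M$ is ample on $T'$.

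Let $h_0$ be the least positive integer with $h_0rD$ principal; then $h\leq rh_0$. The associated cyclic cover of $T'$ has degree $h_0$ and ramification index $q_P$ over $P$. The pullback of $N'$ defines on it a klt $R$-bounded pair with trivial adjoint class. Lemma \ref{lem:upper}, applied on a small $\Q$-factorialisation, gives
$$h_0\vol(N')\leq R^{e_d}.$$
For $d=1$ this inequality is obvious.

Now pass to a high log resolution of $T'$. Give the coefficient $1$ to the exceptional divisors and to the components of $B-B_0$, keep $B_0$ elsewhere, and take $2M$ as the nef part. This pair is lc. It is $R$-bounded, because $r(B_0+2M)=2r(B_0+M)-rB_0$. Its adjoint divisor is big, since $(T',N)$ is klt and $N'$ is ample. By \eqref{eq:round}, we have $1-b_P\leq R^2(b_P-1+1/q_P)$ on the components of $B-B_0$. So the volume of this adjoint divisor is at most $\vol(R^2N')$. Theorem \ref{thm:big} gives $\vol(N')\geq R^{-e_d-2d}$. Altogether $h\leq R^{3e_n}\leq I_n$.

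\smallskip
\emph{Step 4. Every effective divisor on $X$ of positive Iitaka dimension is big.} Put $Q=2^{e_{2n}}$ and $\Lambda=Q^{3n}$. Fix a very ample divisor $L$ on $X$ and let $\delta^n=L^n$. Consider
$$W=(Z\times Z)/G$$
for the diagonal action. Let $L_W=L_1+L_2$ be the sum of the pullbacks of $L$ by the two maps $W\to X$. Then $L_W^{2n}=h\binom{2n}n\delta^{2n}$. In this step, a \emph{gap} of $L$ or $L_W$ means $\eps_{c+1}<Q^{-3}\eps_c$.

Suppose there is a gap, with associated subvariety $V$ of dimension $d$. Let $\widetilde V$ be a component of its preimage in $Z$, respectively $Z\times Z$, and let $G'$ be the stabiliser of $\widetilde V$. Apply Lemma \ref{lem:sub} upstairs, with $R=2$, $\lambda_0=0$ and the pullback of $\Theta$. With Lemma \ref{lem:gap}(a), it shows that the canonical volume of $\widetilde V$ is less than $|G'|/Q$. If $\widetilde V$ were of general type, Theorem \ref{thm:big} for the quotient of an equivariant resolution by $G'$ would give the opposite inequality. So $\widetilde V$ is not of general type.

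Let $H$ be the moving divisor upstairs given by a hyperplane section of the base of the fibration. It is not a big $\Q$-Cartier divisor. Indeed, otherwise the exceptional locus of a resolution of the fibration would be big on the general fibre. Since $Z$ and $Z\times Z$ are terminal with trivial canonical class, that fibre would be of general type.

On $X$ this contradicts the hypothesis of this step. So $L$ has no gap, and
\begin{equation}\label{eq:iso}
\delta/\Lambda\leq\eps_n(L)\leq\eps_1(L)\leq\Lambda\delta.
\end{equation}

On $Z\times Z$ we have $H\sim H_1+H_2$, where the $H_i$ come from $G$-invariant classes on the factors, because $H^1(Z,\OO_Z)=0$. Multiples of these classes descend to $X$. If the fibration were nonconstant along both factors, both $H_i$ would be big, and so would $H$. Hence $V$ is the preimage of a subvariety $V_0\subseteq X$ under one of the maps $W\to X$. The general fibre of this map is $Z$. By \eqref{eq:iso} and Lemma \ref{lem:gap}(a),
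$$h(\delta/\Lambda)^d\leq h\delta^n\,(L^{d-n}\cdot V_0)\leq L_W^d\cdot V\leq Qh^{d/2n}\delta^d.$$
As $d<2n$, this gives $h\leq Q^{12n^3}\leq I_n$.

If $L_W$ has no gap, then $\eps_{2n}(L_W)\geq\Lambda^{-2}h^{1/2n}\delta$. We show in Step 5 that
\begin{equation}\label{eq:diag}
\eps_{2n}(L_W)\leq\max\{64\delta,\eps_1(L)\}.
\end{equation}
With \eqref{eq:iso}, this gives $h\leq\Lambda^{6n}\leq I_n$ and completes the proof.

\smallskip
\emph{Step 5. Proof of \eqref{eq:diag}.} Let $a$ be rational with $64\delta\leq a<\eps_{2n}(L_W)$, and let $k$ be large and divisible. Then $kL_W$ separates jets of order $ak$ at a general point. The space of these jets has dimension $\nu\sim(ak)^{2n}/(2n)!$. Viewed on $Z\times Z$, the space $H^0(W,kL_W)$ is spanned by eigenvectors of $G\times G$. Choose $\nu$ of them whose jets form a basis, and let $\mathcal S$ be their span.

On the smooth locus of $Z\times Z$, let $w\neq0$ be the determinant of their jets of order $ak$. The canonical bundle is trivialised by an eigenform. So $w$ is a section of $\nu k(L_1+L_2)$, and it is an eigenvector of $G\times G$.

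Filter $\mathcal S$ by the order of vanishing along the diagonal. The $i$-th quotient embeds in $H^0(X,\mathcal E_i(2kL))$, where $\mathcal E_i$ is the invariant direct image of the reflexive $i$-th symmetric power of $\Omega^1_Z$. That power is semistable of degree zero, so $\mu_{\max}(\mathcal E_i)\leq0$. For a torsion free sheaf $\mathcal E$ of rank $s$ with $\mu_{\max}(\mathcal E)\leq0$, Langer's form of the Le Potier--Simpson estimate \cite[Theorem 3.3]{Lan06} gives
$$h^0\big(X,\mathcal E(2kL)\big)\leq sL^n\binom{2k+\log(s+1)+n}{n}.$$
For $i<4ak$, the logarithm of the rank of $\mathcal E_i$ is $O(\log k)$. So the sections in $\mathcal S$ which vanish to order at least $4ak$ along the diagonal have codimension at most
$$(1+o(1))\frac{(4ak)^n}{n!}\cdot\frac{(2k\delta)^n}{n!}\leq(1+o(1))\Big(\frac{32\delta}a\Big)^n\nu\leq\frac\nu2.$$
Compute $w$ in a basis adapted to this subspace. At least $\nu/2$ columns vanish to order at least $3ak$ along the diagonal. So $w$ vanishes there to order at least $a\nu k$.

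Restrict $w$ to $Z\times\{z\}$ for a very general $z$. Its divisor is $G$-invariant. It therefore descends to an effective divisor $\Q$-linearly equivalent to $\nu kL$, with multiplicity at least $a\nu k$ at a very general point of $X$. Thus $a\leq\eps_1(L)$, which proves \eqref{eq:diag}.
\end{proof}

\section{Arbitrary Kodaira dimension}

We have $e_k\leq2^{3k^2}$ for $k\geq3$. Hence $\log_2I_n=\prod_{j\leq n}e_{2j+1}\leq2^{27n^3}$.

\begin{proof}[Proof of Theorem \ref{iitaka}]
By Theorem \ref{thm:ab}, we may assume that $K_X+\Delta$ is semiample. Let $f\colon X\to T$ be the associated contraction. If $T$ is a point, apply Theorem \ref{thm:index}. Otherwise Proposition \ref{pro:cbf} gives an $R$-bounded pair on $T$ with $D$ ample and $R=I_{n-1}^{2n}$. For multiples $m$ of $r$ we have
$$H^0\big(X,\lfloor m(K_X+\Delta)\rfloor\big)\simeq H^0\big(T,\lfloor mD\rfloor\big).$$
By Theorem \ref{thm:big}, some $m\leq2R^{e_n}\leq I_n$ has the required property.
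\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume that $X$ is not rationally connected. Let $Z$ be a smooth model of the base of its MRC fibration, and put $p=\dim Z>0$. By \cite{GHS03,BDPP}, $K_Z$ is pseudoeffective. Theorem \ref{iitaka} gives a nonzero section of $kK_Z$ with $k\leq2^{2^{27n^3}}$. Its pullback is a nonzero section of $(\Omega^1_X)^{\otimes pk}$, and $pk\leq2^{2^{28n^3}}$.
\end{proof}

\begin{rem}
The tensor just found lies in $H^0(X,S^k\Omega^p_X)$. So the same bound holds for the variant of Conjecture \ref{mum} in \cite{BC16}. The constants have not been optimised; our recursion actually gives $\log\log I_n=O(n^2\log n)$.
\end{rem}

\section{A lower bound}\label{sec:lower}

The following is a weighted version of an argument of Br\"uckmann and Rackwitz \cite{BR90}.

\begin{pro}\label{pro:wps}
Let $X\subseteq\PP(a_0,\dots,a_{n+1})$ be a well formed quasi-smooth hypersurface with $K_X=\OO_X(1)$, and put $a=\min a_i$. Then a resolution of $X$ has no nonzero covariant tensor of degree $m$ with $0<m<na$.
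\end{pro}

\begin{proof}
It suffices to treat the Schur powers $S_\lambda\Omega^1$ with $|\lambda|=m$. Write $\lambda=\mu+(k,\dots,k)$, where $\mu$ has at most $n-1$ rows; then $k<a$. Let $C$ be the punctured affine cone over $X$, which is smooth of dimension $n+1$. A nonzero section of $S_\lambda\Omega^1$ gives a nonzero section of $S_\mu\Omega^1_C$ of weight $k$.

The Schur complex of the conormal sequence
$$0\to\OO_C\to\textstyle\bigoplus\OO_C\,dx_i\to\Omega^1_C\to0$$
is a free resolution of $S_\mu\Omega^1_C$ of length at most $n-1$. Moreover $H^i(C,\OO_C)=0$ for $0<i<n$. So our section lifts to $S_\mu(\bigoplus\OO_C\,dx_i)$. If $\mu\neq0$, all sections of this sheaf have weight at least $a$. If $\mu=0$, then $0<k<a$, and there are no functions of weight $k$. In both cases we have a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
For all large $n$, Esser, Totaro and Wang \cite{ETW23} construct hypersurfaces as in Proposition \ref{pro:wps} with canonical singularities and with $H^0(X,kK_X)=0$ for $1\leq k\leq2^{2^{(n-4)/2}}$. Their resolutions are of general type, and $a>2^{2^{(n-4)/2}}$.
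\end{proof}

\end{document}
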